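# On the genus and gonality of dynatomic curves in positive characteristic

Claude

*Autonomous unpublished manuscript*

Let $K$ be the function field of a curve $B$ over an algebraically closed field $k$, and let $f\in K(z)$ be a rational map of degree $d\ge2$. A point $x\in\mathbb P^1(\overline K)$ determines a smooth projective curve with function field $K(x)$. We denote by $D(x)$ its degree over $B$, by $g(x)$ its genus, and by $\gamma(x)$ its gonality. For preperiodic $x$ these are the dynatomic curves, which play the part of modular curves in dynamics. Over $\mathbb C$ a good deal is known about their growth. For $f=z^d+t$, Morton [M] computed the genera of the curves of periodic points, and Doyle and Poonen [DP] proved that the gonality tends to infinity. Recently Ji and Xie [JX] showed that $\gamma(x)\to\infty$ for every non-isotrivial $f$, and that $g(x)/D(x)\to\infty$ unless $f$ is a flexible Lattès map.

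Much less is known when $\operatorname{char}k=p>0$. The method of [JX] rests on currents and bifurcations, and the coverings in question may now be wildly ramified or inseparable. The gonality is known to tend to infinity for $z^d+t$, $p\nmid d$, by a count of points over a finite field [DP]. This method was extended to some further families in [DF]. For $z^d+t$ it bounds the gonality from below by a power of the degree, but it gives no exponential growth in the period, since the irreducibility of the dynatomic polynomials modulo $p$ is unknown.

Here we consider, in characteristic $p$, all separable maps whose Lyapunov exponent is non-zero at some place of $K$. This class contains every separable non-isotrivial map which is not postcritically finite, and also the Drinfeld modules of generic characteristic. For such a map we prove that all dynatomic curves of sufficiently large degree $D$ satisfy
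$$
C^{-1}D\log D\le g\le CD\log D,\qquad \gamma\ge C^{-1}D^{\theta},
$$
where $C,\theta>0$ depend on $f$. Consequently, almost all points of period $n$ lie on curves whose gonality is exponential in $n$. The estimates extend to points of small canonical height. We also obtain the Bogomolov property for extensions of $K$ of bounded root discriminant. (For the Weil height over number fields, see [H].) We do not prove that one can take $\theta=1$, and inseparable maps are not treated.

In §1 we study the vector bundles on $B$ formed by binary forms of canonical norm at most one, and obtain the upper bound for the genus. In §2 we prove a zero estimate for the pairs $(x,dx/dt)$, after a purely inseparable change of the ground field.

The lower bound for the genus comes from §3. There we construct symmetric differentials which vanish on every curve of small height and small ramification. This way of using differentials goes back to Bogomolov and to Vojta [V]; see [K] for related inequalities in characteristic $p$. In our situation the gain is supplied by the growth of the derivative of $f^n$. Only the degree of the canonical divisor enters, so no tameness is needed.

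In §4 we show that a pencil of degree $\gamma$ on a dynatomic curve forces $g=O(D\log 2\gamma)$. This takes the place of the Castelnuovo–Severi inequality used in [DP], which gives $O(D\gamma)$. The main theorems are stated in 4.3.

## §0. Notation and known facts

### 0.1. Fields and curves

The field $k$ is algebraically closed of characteristic $p>0$. The curve $B$ is smooth and projective of genus $g_B$, and its closed points $v$ are the places of $K=k(B)$. We use the following notation.

- $\mathcal O_v$ is the local ring of $B$ at $v$, and $|a|_v=\exp(-\operatorname{ord}_va)$.
- $\mathbb C_v$ is the completion of an algebraic closure of $K_v$.
- $t$ is a fixed element of $K\setminus K^p$, and $\partial=d/dt$. The derivation $\partial$ extends to $K^{\rm sep}$, and acts on $K(z)$ with $\partial z=0$. A prime denotes $d/dz$.
- $V_N$ is the space of forms of degree $N$ in $X=(X_0,X_1)$ over $K$.
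- $X\wedge Y=X_0Y_1-X_1Y_0$, and $\|X\|_v=\max(|X_0|_v,|X_1|_v)$.

Let $L/K$ be a finite extension, not necessarily separable, of genus $g_L$. For a place $w$ of $L$ above $v$, let $e_w$ be the ramification index; then $\sum_{w|v}e_w=[L:K]$. We put $|\cdot|_w=\exp(-\operatorname{ord}_w(\cdot)/e_w)$, both for functions and for differentials. Thus for a non-zero $\vartheta\in\Omega_{L/k}^{\otimes m}$,
$$
\sum_we_w\log|\vartheta|_w=-m(2g_L-2).\tag1
$$
The image of $dt$ in $\Omega_{L/k}$ is zero exactly when $L/K$ is inseparable.

Put
$$
\delta(L)=\frac{2g_L}{[L:K]},\qquad \delta(x)=\delta(K(x)).
$$
If $L/K$ is separable, its (logarithmic) *root discriminant* is the degree of the discriminant divided by $[L:K]$. By the Hurwitz formula it differs from $\delta(L)$ by at most $2g_B+2$.

Let $Z\subset\mathbb P^1(\overline K)$ be a finite set, stable under conjugation over $K$. We denote by $\deg Z$ the sum of $D(x)$ over representatives of its conjugacy classes. We have $\#Z\le\deg Z$, with equality if all points of $Z$ are separable over $K$.

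### 0.2. Canonical heights

(See [BR, Ch. 10].)

Fix a lift $\Phi=(\Phi_0,\Phi_1)\in V_d^2$ of $f$, where $z=X_1/X_0$. Fix a finite non-empty set $S$ of places such that for $v\notin S$ the coefficients of $\Phi$ and the element $t$ lie in $\mathcal O_v$, and $\operatorname{Res}\Phi\in\mathcal O_v^*$. We also regard $S$ as a reduced divisor, of degree $s$. Put $\mathbf 1_v=1$ for $v\in S$, and $\mathbf 1_v=0$ otherwise.

The function $G_v(X)=\lim d^{-n}\log\|\Phi^n(X)\|_v$ on $\mathbb C_v^2\setminus0$ satisfies $G_v\circ\Phi=dG_v$. For $w|v$ we write $G_w$ for the induced function on $L^2\setminus0$. There is an integer $c\ge1$ such that, for all $L$ and all $w|v$,
$$
\bigl|G_v(X)-\log\|X\|_v\bigr|\le c\mathbf 1_v,\qquad \log|dt|_w\le c\mathbf 1_v.\tag2
$$
(The second inequality holds because the differential of a prime element of $\mathcal O_v$ is regular at $w$.)

If $X\in L^2$ represents $x$, the canonical height of $x$ is
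$$
\hat h(x)=\frac1{[L:K]}\sum_we_wG_w(X).
$$
It is non-negative and satisfies $\hat h\circ f=d\hat h$. It differs from the Weil height $h$ by at most $cs$.

For a non-zero form $A$ of degree $N$ over $\mathbb C_v$, put
$$
|A|_v(x)=|A(X)|_v\exp(-NG_v(X)),\qquad \|A\|_v=\sup_x|A|_v(x),\qquad I_v(A)=\int\log|A|_v\,d\mu_v .
$$
Here $x$ runs over $\mathbb P^1(\mathbb C_v)$, and $\mu_v$ is the equilibrium measure of $f$ on the Berkovich line. For $v\notin S$ the norm $\|A\|_v$ is the Gauss norm, and $I_v(A)=\log\|A\|_v$. Since $\mu_v$ is an invariant probability measure,
$$
I_v(AA')=I_v(A)+I_v(A'),\qquad I_v(A\circ\Phi)=I_v(A),\qquad I_v(A)\le\log\|A\|_v.\tag3
$$
The formula for the normalized Green function of $\mu_v$ reads
$$
I_v(X\wedge Y)=G_v(Y)+r_v,\qquad r_v=-\frac{\log|\operatorname{Res}\Phi|_v}{d(d-1)}.\tag4
$$
By the product formula, $\sum_vr_v=0$.

### 0.3. Lyapunov exponents

For $X\in L^2$ put $\omega(X)=X_0\,dX_1-X_1\,dX_0\in\Omega_{L/k}$. We have $\omega(aX)=a^2\omega(X)$ for $a\in L$, whence
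$$
|\omega(X)|_w\le\|X\|_w^2.\tag5
$$
By Euler's identity, there are forms $J_n\in V_{2d^n-2}$ and $R_n\in V_{2d^n}$ such that
$$
\omega(\Phi^nX)=J_n(X)\,\omega(X)+R_n(X)\,dt\tag6
$$
for all $L$ and $X$. With $J=J_1$ we have $f'=X_0^2J/\Phi_0^2$ and $J_n=\prod_{i<n}J\circ\Phi^i$.

Let $f$ be separable, so that $J\ne0$, and put $\chi_v=I_v(J)$. The function $\log|J|_v$ differs from the logarithm of the spherical derivative of $f$ by a continuous coboundary. Hence $\chi_v$ is the Lyapunov exponent of $\mu_v$; in particular, it is invariant under conjugation. From (3) and (4) we get
$$
I_v(J_n)=n\chi_v,\qquad \sum_v\chi_v=\sum_{J(a)=0}\hat h(a)\ge0,\tag7
$$
the critical points $a$ being counted with multiplicities. For $v\notin S$ we have $\chi_v\le0$. Put
$$
\lambda=\sum_v\max(\chi_v,0).
$$
From now on we make the following assumption.

$(*)$ *The map $f$ is separable, and $\chi_v\ne0$ for at least one $v$.*

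By (7), the second part of $(*)$ means that $\lambda>0$.

### 0.4. Examples

1. Let $f$ be separable and non-isotrivial, with a critical point $a$ which is not preperiodic. For a non-isotrivial map, only preperiodic points have canonical height zero [B2]. Hence $\hat h(a)>0$, and $(*)$ holds by (7).

2. Let $f=az+P(z^p)$, where $P$ is a non-constant polynomial and $a\in K\setminus k$. Take $\Phi_0=X_0^d$. Then $I_v(X_0)=0$ by (3), and $\chi_v=\log|a|_v$. Thus $(*)$ holds, although $f$ is postcritically finite.

3. Some assumption is necessary for the genus estimate. Let $p$ be odd, and let $f$ come from doubling on the Legendre curve over $k(t)$. The fields of $2$-power torsion are tame and ramify at three places only. Therefore $g=O(D)$ for the corresponding dynatomic curves.

## §1. Bundles of binary forms

### 1.1. Small bases

The lattices $E_{N,v}=\{A\in V_N\mid \|A\|_v\le1\}$ are the stalks of a vector bundle $\mathcal E_N$ on $B$ with generic fibre $V_N$. For an integer $l$, put
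$$
V_N(l)=H^0(B,\mathcal E_N(lS))=\{A\in V_N\mid \log\|A\|_v\le l\mathbf 1_v\text{ for all }v\}.
$$
Clearly $V_N(l)V_{N'}(l')\subset V_{N+N'}(l+l')$. Let
$$
l_N=(2d-2)c\,\lceil\log_d(N+1)\rceil .
$$
Bases of the following kind were used by Baker [B1] and Looper [L].

**Lemma 1.1.** *The set $V_N(l_N)$ spans $V_N$ over $K$. In particular, $\deg\mathcal E_N\ge-(N+1)sl_N$.*

*Proof.* The case $N=0$ is clear. The ring $K[X]/(\Phi_0,\Phi_1)$ vanishes in degrees greater than $2d-2$. Hence $K[X]$ is generated over $K[\Phi_0,\Phi_1]$ by the monomials of degree at most $2d-2$. So $V_N$ is spanned by the products of such monomials with forms $A\circ\Phi$, where $\deg A\le N/d$.

By (2), the logarithm of the norm of each of these monomials is at most $(2d-2)c\mathbf 1_v$. Moreover, $\|A\circ\Phi\|_v=\|A\|_v$. Since $\lceil\log_d(N+1)\rceil$ is the number of digits of $N$ in base $d$, induction applies. ∎

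### 1.2. Multiplication by a form

**Proposition 1.2.** *Let $U\in V_a$, $U\ne0$. For any $v$ and $N$, the length of the $\mathcal O_v$-module*
$$
(E_{N+a,v}+UE_{N,v})/E_{N+a,v}
$$
*is at least $(N+1)(I_v(U)-sl_N)$.*

It is essential that the error term does not depend on $U$.

*Proof.* The module is isomorphic to $E_{N,v}/E'$, where $E'=\{A\in E_{N,v}\mid UA\in E_{N+a,v}\}$. Let $\pi$ be a prime element of $\mathcal O_v$. Choose a basis $A_0,\dots,A_N$ of $E_{N,v}$ and integers $n_i\ge0$ such that the $\pi^{n_i}A_i$ form a basis of $E'$. The length equals $\sum n_i$, and $\log\|UA_i\|_v\le n_i$. Let $\Delta_v$ be the determinant of the $A_i$ in the basis of monomials.

Fix $\varepsilon>0$. Choose vectors $Y_0,\dots,Y_N\in\mathbb C_v^2\setminus0$, representing points $y_j$, one after another. At step $j$, apply the inequality in (3) to the form $U\prod_{i<j}(X\wedge Y_i)$. In view of (4), we can arrange that
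$$
\log|U|_v(y_j)+\sum_{i<j}\bigl(\log|Y_j\wedge Y_i|_v-G_v(Y_j)-G_v(Y_i)\bigr)\ge I_v(U)+jr_v-\varepsilon .
$$
On the other hand,
$$
\det\bigl(U(Y_j)A_i(Y_j)\bigr)=\pm\Delta_v\prod_jU(Y_j)\prod_{i<j}(Y_j\wedge Y_i),
$$
and the logarithm of the absolute value of this determinant is at most $\sum n_i+(N+a)\sum_jG_v(Y_j)$. Summing the previous inequalities over $j$ and letting $\varepsilon\to0$, we obtain
$$
\sum n_i\ge(N+1)I_v(U)-\beta_v,\qquad \beta_v=-\log|\Delta_v|_v-\binom{N+1}2r_v .
$$

The number $\beta_v$ does not depend on $U$. Taking $U=1$, we see that $\beta_v\ge0$ for every $v$. Since $\sum_v\beta_v=-\deg\mathcal E_N$, Lemma 1.1 gives $\beta_v\le(N+1)sl_N$. ∎

### 1.3. An upper bound for the genus

**Lemma 1.3.1.** *Let $L=K(x)$, let $X\in L^2$ represent $x$, and let $L'\supset k$ be a subfield of finite index $r$ in $L$. Suppose that the values $A(X)$, $A\in V_N(l)$, span $L$ over $L'$. Then*
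$$
g(x)\le D(x)\bigl(N\hat h(x)+sl\bigr)+rg_{L'} .
$$

*Proof.* These values are sections of the divisor
$$
\mathfrak d=\sum_w\bigl\lfloor e_w(NG_w(X)+l\mathbf 1_v)\bigr\rfloor\,w,
$$
whose degree is at most $D(x)(N\hat h(x)+sl)$. The direct image of $\mathcal O(\mathfrak d)$ on the curve of $L'$ is generically generated by its global sections, so its degree is non-negative. Comparing Euler characteristics, we get $\deg\mathfrak d+1-g(x)\ge r(1-g_{L'})$. ∎

**Proposition 1.3.2.** *There is a constant $c_1$ such that for all $x$*
$$
\delta(x)\le2D(x)\hat h(x)+c_1\log(2D(x)).
$$

*Proof.* Apply Lemmas 1.1 and 1.3.1 with $L'=K$, $N=D(x)-1$ and $l=l_N$. ∎

## §2. A zero estimate

### 2.1. Invariant tensors

**Lemma 2.1.** *Let $u\in\overline K(z)$ satisfy $u\circ f=(f')^Mu$ with an integer $M\ge1$. Then $u=0$.*

*Proof.* Suppose $u\ne0$. Then $U=X_0^{2M}u(X_1/X_0)$ is a quotient of two forms, and $U\circ\Phi=J^MU$. By (3), $M\chi_v=0$ for all $v$, contrary to $(*)$. ∎

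### 2.2. Periodic curves

We say that $f$ is *primitive* if it is not conjugate over $K$ to a map with coefficients in $K^p$. Consider the rational self-map of the plane
$$
F(z,\xi)=\bigl(f(z),\ f'(z)\xi+\partial f(z)\bigr).
$$
If $x\in K^{\rm sep}$ and $y=f(x)\ne\infty$, then $F(x,\partial x)=(y,\partial y)$.

**Proposition 2.2.** *Let $f$ be primitive. Then no irreducible curve in the plane over $\overline K$, other than a line $z=\mathrm{const}$, is mapped into itself by an iterate of $F$.*

*Proof.* Assume that such a curve exists. Let $\mathcal C$ be the union of the closures of its images under the iterates of $F$, together with their conjugates over $K$. This is a finite union of non-vertical curves, and $F$ maps it into itself.

*Step 1: $\mathcal C$ is the graph of a function $\eta\in K(z)$.*

Let $\Sigma$ be the set of elements $\xi$ of an algebraic closure of $K(z)$ such that $(z,\xi)\in\mathcal C$. It is finite, non-empty, and stable under conjugation over $K(z)$. Extend the $\overline K$-linear substitution $z\mapsto f(z)$ to an automorphism $\sigma$ of this algebraic closure. The invariance of $\mathcal C$ means that $f'\Sigma+\partial f\subset\sigma\Sigma$. Both sets have the same number $b$ of elements, so they coincide.

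The product $\Delta$ of all differences $\xi-\xi'$, where $\xi\ne\xi'$ are in $\Sigma$, is purely inseparable over $K(z)$. It satisfies $\sigma\Delta=(f')^{b(b-1)}\Delta$. Applying Lemma 2.1 to a power of $\Delta$, we get $b=1$. Thus $\Sigma=\{\eta\}$, where $\eta$ is purely inseparable over $K(z)$.

Let $q$ be the least power of $p$ such that $u=\eta^q\in K(z)$. We have
$$
u\circ f=(f')^qu+(\partial f)^q.
$$
Suppose $q>1$. Differentiation in $z$ gives $u'\circ f=(f')^{q-1}u'$, so $u'=0$ by Lemma 2.1. Applying $\partial$ now gives $(\partial u)\circ f=(f')^q\partial u$, so $\partial u=0$. Since $t,z$ is a $p$-basis of $K(z)$, the element $u$ is a $p$th power. This contradicts the choice of $q$. Hence $\eta\in K(z)$, and $\eta\circ f=f'\eta+\partial f$.

The last equality says that the derivation $\nabla=\partial+\eta\,d/dz$ of $K(z)$ commutes with the substitution $z\mapsto f(z)$.

*Step 2: $\nabla$ preserves $K[z]$ and $K[1/z]$.*

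For $a\in\mathbb P^1(\overline K)$ put $z_a=z$ if $a\ne\infty$, and $z_\infty=1/z$. Let $n(a)\ge0$ be the order of the pole of $\nabla z_a$ at $a$. Write $z_{f(a)}\circ f=\varphi(z_a)$. Then
$$
(\nabla z_{f(a)})\circ f=\partial\varphi(z_a)+\varphi'(z_a)\,\nabla z_a ,
$$
and both $\partial\varphi(z_a)$ and $\varphi'(z_a)$ are regular at $a$. It follows that $n(a)\ge\deg_a(f)\,n(f(a))$.

Suppose that the maximum of $n$ is positive. The set where it is attained is finite and non-empty. By the last inequality, it contains $d$ distinct preimages of each of its points, which is impossible. Hence $\eta$ is a polynomial of degree at most $2$, as required.

*Step 3: descent.*

The derivation $\nabla^p$ is trivial on $K$ and commutes with the substitution. So $u=\nabla^pz$ satisfies $u\circ f=f'u$, and $\nabla^p=0$ by Lemma 2.1.

Now we use Cartier's descent. Since $\nabla t=1$, we have $\prod_{i=0}^{p-1}(t\nabla-i)=t^p\nabla^p=0$. Therefore any $\nabla$-stable $K$-subalgebra $R\subset K(z)$ equals
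$$
\bigoplus_{i=0}^{p-1}t^iR^\nabla=R^\nabla\otimes_{K^p}K,
$$
where $R^\nabla$ is the kernel of $\nabla$ in $R$. In particular, the spectra of $K[z]^\nabla$ and $K[1/z]^\nabla$ glue to a curve over $K^p$ which becomes $\mathbb P^1$ over $K$. By Tsen's theorem it is $\mathbb P^1$ already over $K^p$.

Thus $K(z)^\nabla=K^p(y)$ for some $y$ with $K(y)=K(z)$. This field is stable under the substitution, so $y\circ f\in K^p(y)$. Hence $f$ is not primitive, a contradiction. ∎

### 2.3. Orbits on a curve

**Proposition 2.3.** *Let $f$ be primitive and $m\ge1$. There is a constant $C(m)$ with the following property. Let $P\in K[z,\xi]$ be non-zero, of degree at most $N$ in $z$ and at most $m$ in $\xi$, where $N\ge1$. Then at most $C(m)N$ points $x\in K^{\rm sep}$ satisfy*
$$
x_j\ne\infty,\qquad P(x_j,\partial x_j)=0\qquad(0\le j\le m),
$$
*where $x_j=f^j(x)$.*

*Proof.* Over $\overline K$, the polynomial $P$ is the product of a polynomial $P_0(z)$ and of at most $m$ irreducible factors involving $\xi$. For $x$ as above there are two possibilities. Either some $x_j$ is a root of $P_0$, or two points $(x_i,\partial x_i)$ and $(x_j,\partial x_j)$, $i<j$, are zeros of the same irreducible factor $Q$ involving $\xi$.

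In the second case, multiply $Q\circ F^{j-i}$ by the $(N+2m)$th power of the denominator of $f^{j-i}$. We get a polynomial $Q^*$ of degree at most $(N+2m)d^m$ in $z$ and at most $m$ in $\xi$. By Proposition 2.2, $Q$ does not divide $Q^*$. By Bézout's theorem on $\mathbb P^1\times\mathbb P^1$, these polynomials have at most $mN+m(N+2m)d^m$ common zeros, and $(x_i,\partial x_i)$ is one of them.

Thus one of $x_0,\dots,x_m$ belongs to a set of $O_m(N)$ points depending only on $P$. Each of these points has at most $d^m$ preimages under any $f^j$ with $j\le m$. ∎

## §3. Ramification of points of small height

### 3.1. Symmetric differentials

**Proposition 3.1.** *Let $0<\varepsilon<\lambda/2$. There are integers $m\ge2$ and $n_0$ such that the following holds for $n\ge n_0$ and $N=2m^2d^n$. There exist forms $A_b\in V_{N-2b}$ $(0\le b\le m)$, not all zero, and a non-zero form $A^*\in V_{N-2m}$, with this property. If $L/K$ is finite, $X\in L^2$ represents $x$, and*
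$$
\delta(L)\le(\lambda/2-\varepsilon)n,\qquad \hat h(x)\le d^{-n},\tag8
$$
*then:*

1. *$\sum_bA_b(X)\,\omega(X)^b\,dt^{m-b}=0$ in $\Omega_{L/k}^{\otimes m}$;*
2. *$A^*(X)\,\omega(X)^m=0$ if $L/K$ is inseparable.*

*Proof.* For the moment $m\ge2$ and $n\ge1$ are arbitrary.

*Step 1: a vector bundle.*

Let $\omega,\tau$ be indeterminates, and put $\omega_n=J_n\omega+R_n\tau$. In the space $\bigoplus_{b=0}^mV_{N-2b}\,\omega^b\tau^{m-b}$ consider the lattices
$$
\mathcal F_v=\sum_bE_{N-2b,v}\,\omega^b\tau^{m-b}\qquad\text{if }\chi_v\le0,
$$
$$
\mathcal F_v=\sum_bE_{N-2b,v}\,\omega^b\tau^{m-b}+\sum_bE_{N_b,v}\,\omega_n^b\tau^{m-b}\qquad\text{if }\chi_v>0,
$$
where $N_b=N-2bd^n$. They define a vector bundle $\mathcal F$ on $B$.

*Step 2: its slope.*

Filter $\mathcal F$ by the degree in $\omega$. The $b$th quotient $\mathcal G_b$ is a bundle with generic fibre $V_{N-2b}$, and it contains $\mathcal E_{N-2b}$. At a place with $\chi_v>0$, its stalk also contains $J_n^bE_{N_b,v}$. There are at most $s$ such places, and $I_v(J_n^b)=bn\chi_v$. Therefore Lemma 1.1 and Proposition 1.2 give
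$$
\deg\mathcal G_b\ge(N_b+1)\,bn\lambda-s(s+1)l_N\operatorname{rk}\mathcal G_b .
$$

We have $\operatorname{rk}\mathcal G_b\le N+1$ and $N_b+1\ge(1-1/m)(N+1)$. Also $s(s+1)l_N\le c_2(n+m)$, where $c_2$ does not depend on $m$ or $n$. Summing over $b$, we see that the slope of $\mathcal F$ is at least
$$
\mu=\frac{m-1}2\,n\lambda-c_2(n+m).
$$
The same lower bound holds for the slope of $\mathcal G_m$.

Fix $v_0\in S$ and put $M=\lfloor\mu\rfloor-g_B$. By the Riemann–Roch theorem there are non-zero sections
$$
P=\sum_bA_b\,\omega^b\tau^{m-b}\in H^0(\mathcal F(-Mv_0)),\qquad A^*\in H^0(\mathcal G_m(-Mv_0)).
$$

*Step 3: evaluation.*

Given $X\in L^2\setminus0$, evaluate the coefficients at $X$ and substitute $\omega(X)$ for $\omega$ and $dt$ for $\tau$. This is a $K$-linear map $Q\mapsto Q[X]$ with values in $\Omega_{L/k}^{\otimes m}$. By (6), it replaces $\omega_n$ by $\omega(\Phi^nX)$. By (2) and (5),
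$$
\log|\omega(\Phi^jX)|_w\le2d^jG_w(X)+2c\mathbf 1_v\qquad(j\ge0).
$$
Checking on the generators of $\mathcal F_v$, we obtain
$$
\log|Q[X]|_w\le NG_w(X)+2cm\mathbf 1_v\qquad\text{for }Q\in\mathcal F_v,\ w|v.\tag9
$$
For $Q=P$ and $v=v_0$ the right-hand side can be decreased by $M$.

Suppose that $P[X]\ne0$. Multiply (9) by $e_w$, sum over $w$, and use (1). We get
$$
m\,\delta(L)\ge M-N\hat h(x)-2cms .
$$
If $\hat h(x)\le d^{-n}$, this implies
$$
\delta(L)\ge\Bigl(\frac\lambda2-\frac{\lambda/2+c_2}m\Bigr)n-c_3(m),
$$
where $c_3(m)$ does not depend on $n$, $L$ or $x$. Choose $m$ with $(\lambda/2+c_2)/m\le\varepsilon/2$, and then $n_0>2c_3(m)/\varepsilon$. For $n\ge n_0$ we have contradicted (8). This proves the first assertion.

If $L/K$ is inseparable, then $dt=0$ in $\Omega_{L/k}$, and $Q[X]$ depends only on the image of $Q$ in the last quotient. Every element of the stalk of $\mathcal G_m$ at $v$ lifts to $\mathcal F_v$. Hence $A^*(X)\omega(X)^m$ satisfies the same local bounds as $P[X]$, and vanishes for the same reason. ∎

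### 3.2. Counting points with small discriminant

There is a largest power $q$ of $p$ such that $f$ is conjugate over $K$ to a map with coefficients in $K^q$. Indeed, conjugacy classes of maps of degree $d$ over algebraically closed fields are the points of an affine scheme over $\mathbb Z$ [Si]. If $q$ were unbounded, the coordinates of the point defined by $f$ would lie in $\bigcap K^q=k$. Then $f$ would be conjugate over $\overline K$ to a separable map with constant coefficients, and all $\chi_v$ would vanish. Note that $q=1$ exactly when $f$ is primitive.

Fix a number $\kappa$ with
$$
0<\kappa<\frac\lambda{2q\log d},\tag{10}
$$
and put
$$
Z(T)=\{x\in\mathbb P^1(\overline K)\mid \hat h(x)\le1/T,\ \ \delta(x)\le\kappa\log T\}.
$$

**Proposition 3.2.** *There are $T_0,C_0\ge1$ such that for $T\ge T_0$ the set $Z(T)$ is finite, and $\deg Z(T)\le C_0T$.*

*Proof.* First let $f$ be primitive. Choose $\varepsilon>0$ with $\kappa\log d<\lambda/2-\varepsilon$, and take $m$ from Proposition 3.1. Define $n$ by $d^{n+m}\le T<d^{n+m+1}$. For large $T$ we have $n\ge n_0$ and $\kappa\log T\le(\lambda/2-\varepsilon)n$. If $x\in Z(T)$, then (8) holds for $L=K(x)$ and each of the points $x_j=f^j(x)$, $0\le j\le m$. There are three kinds of points $x$.

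1. Some $x_j$ equals $\infty$. These points form a finite set independent of $T$.

2. The point $x$ is separable, and all $x_j$ are finite. For $X=(1,x_j)$ we have $\omega(X)=\partial x_j\,dt$. So the non-zero polynomial $\sum_bA_b(1,z)\xi^b$ vanishes at all $(x_j,\partial x_j)$. By Proposition 2.3 there are at most $C(m)N$ such points.

3. The point $x$ is inseparable. The space $\Omega_{L/k}$ is spanned by $dt=0$ and $dx$, so $dx\ne0$. Therefore $A^*(1,x)=0$. These points form a set of degree at most $N$.

Since $N\le2m^2T$, the assertion follows.

In general we may assume that $f$ has coefficients in $K_0=K^q$. Over $K_0$ the map $f$ is primitive. Passing from $K$ to $K_0$ divides $\hat h$ and all $\chi_v$ by $q$, so $(*)$ and (10) hold over $K_0$.

The extension $K(x)/K_0(x)$ is purely inseparable. Hence these two fields have the same genus, while $[K(x):K]\le[K_0(x):K_0]$. It follows that $Z(T)$ is contained in the corresponding set for $K_0$. The conjugacy classes over $K$ and over $K_0$ are the same, so $\deg Z(T)$ does not exceed the degree of that set. ∎

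*Remark.* The range (10) cannot in general be enlarged by more than a factor $2$. Let $p$ be odd and $f=z^2+t$ over $k(t)$, so that $q=1$ and $\lambda=1/2$. For $a\in k$, the roots of $f^n(z)-a$ have height $2^{-n-1}$. This polynomial has a tame splitting field and a discriminant of degree $n2^{n-1}$. So one of its roots has $\delta\le n/2+O(1)$. As $a$ varies, we see that $Z(T)$ is infinite for large $T$ when $\kappa>\lambda/\log d$.

### 3.3. Points of bounded degree

**Corollary 3.3.** *There is $a\ge1$ such that, for every $r\ge1$, at most $C_0(2r)^a$ points $y$ satisfy $D(y)\le r$ and $\hat h(y)\le(2r)^{-a}$.*

*Proof.* By Proposition 1.3.2, such a point has $\delta(y)\le2+c_1\log2r$. If $a$ is large enough, then $T=(2r)^a\ge T_0$ and $y\in Z(T)$. ∎

## §4. Gonality

### 4.1. Separation of points

By a *pair* we mean $(v,\alpha)$ with $v\notin S$ and $\alpha\in\mathbb P^1(k)$. A form $A\in E_{N,v}$ *vanishes at* $(v,\alpha)$ if its reduction at $v$ vanishes at $\alpha$. A point $y\in\mathbb P^1(\overline K)$ *passes through* $(v,\alpha)$ if its minimal form over $K$, scaled to have norm $1$ at $v$, vanishes at $(v,\alpha)$. Equivalently, the pair lies on the closure of $y$ in $B\times\mathbb P^1$.

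**Proposition 4.1.** *There is a constant $c_4$ with the following property. Let $\Gamma$ be a set of $r\ge1$ pairs, and let $0<\rho\le1$. Assume that no point $y$ with $D(y)\le r$ and $\hat h(y)\le\rho$ passes through a pair of $\Gamma$. Then there are*
$$
N\le c_4r^2/\rho,\qquad l\le c_4\log(2r/\rho)
$$
*such that, for each pair of $\Gamma$, some form in $V_N(l)$ vanishes at all the other pairs of $\Gamma$ but not at this one.*

*Proof.* Let $j$ be the least integer such that
$$
d^j\rho>r(r+2g_B)+cs.\tag{11}
$$
Put $N=d^j+2r$ and $l=3l_N+2g_B$. These numbers satisfy the required bounds.

Choose a vector in $k^2$ representing each $\alpha$. Evaluation gives a surjection from $\mathcal E_N$ to the skyscraper sheaf $k^\Gamma$; let $\mathcal K$ be its kernel. It suffices to prove that $H^1(\mathcal K(lS))=0$.

Suppose the contrary. By Serre duality there is a non-zero homomorphism $\mathcal K(lS)\to\Omega_B$. Let $\psi\colon V_N\to\Omega_{K/k}$ be its generic fibre, and let $\mathfrak p$ be the reduced divisor formed by the places occurring in $\Gamma$. Since $\mathcal E_N(-\mathfrak p)\subset\mathcal K$, we have
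$$
\psi(A)\in H^0\bigl(\Omega_B(\mathfrak p-2g_BS)\bigr)\qquad\text{for }A\in V_N(3l_N).\tag{12}
$$
If such a differential has no pole on $\mathfrak p$, it is zero for reasons of degree. This is the case whenever $A$ vanishes on $\Gamma$.

*Step 1: $\psi$ annihilates the multiples of a form of small degree.*

By Lemma 1.1, $\dim_kV_r(l_r)\ge r+1$. So a non-zero $W_0\in V_r(l_r)$ vanishes on $\Gamma$. Then $\psi$ is zero on $W_0V_{N-r}(l_N)$, and hence on $W_0V_{N-r}$. Let $W$ be a non-zero form of the least degree $e$ such that $\psi(WV_{N-e})=0$. We have $1\le e\le r$.

*Step 2: some root $y$ of $W$ passes through a pair of $\Gamma$.*

Suppose not. Let $v$ occur in $\mathfrak p$, and scale $W$ to have norm $1$ at $v$. By Gauss's lemma, $W$ vanishes at no pair of $\Gamma$ above $v$. Since $N-e\ge r$, we get
$$
E_{N,v}=\mathcal K_v+WE_{N-e,v}.
$$
Hence none of the differentials (12) has a pole on $\mathfrak p$, and all of them are zero. By Lemma 1.1, $\psi=0$, a contradiction.

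*Step 3: the height of $y$.*

Write $\Phi^j=(\Psi_0,\Psi_1)$. Both forms lie in $V_{d^j}(c)$, and $c\le l_N$. Put $N'=N-d^j-e+1$. By Lemma 1.1, choose a basis $(A_i)$ of $V_{e-1}$ in $V_{e-1}(l_N)$, and a basis $(A'_{i'})$ of $V_{N'}$ in $V_{N'}(l_N)$. For $Q=(Q_0,Q_1)$ put $U_Q=Q_0\Psi_0+Q_1\Psi_1$. Extend $\psi$ linearly over $\overline K$, and consider the matrix with $e$ rows
$$
\mathsf M(Q)=\bigl(\psi(A_iA'_{i'}U_Q)\bigr)_{i,i'} .
$$
Its entries are linear forms in $Q$. By (12), their coefficients lie in $H^0(\Omega_B(\mathfrak p))$.

For a general $Q\in k^2$ the forms $U_Q$ and $W$ are coprime. Since $N-e+1\ge d^j+e-1$, we then have
$$
U_QV_{N'}+WV_{N-2e+1}=V_{N-e+1}.
$$
A linear relation between the rows of $\mathsf M(Q)$ would thus give a non-zero $A\in V_{e-1}$ with $\psi(AV_{N-e+1})=0$. This contradicts the choice of $e$. So some $e\times e$ minor $\Delta(Q)$ is a non-zero binary form.

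The coefficients of $\Delta$ are sections of $\Omega_B(\mathfrak p)^{\otimes e}$. Hence the height of the vector of its coefficients is at most $r(r+2g_B)$. By Gauss's lemma this height is the sum of the heights of the roots of $\Delta$.

Now let $Y\in\overline K^2$ represent $y$, and take $Q=(\Psi_1(Y),-\Psi_0(Y))$. Then $U_Q$ vanishes at $y$, so $U_Q\cdot W/(X\wedge Y)$ is divisible by $W$. The form $W/(X\wedge Y)$ therefore gives a relation between the rows of $\mathsf M(Q)$, and $\Delta(Q)=0$. The height of this root is $h(f^j(y))$. Consequently,
$$
d^j\hat h(y)\le h(f^j(y))+cs\le r(r+2g_B)+cs .
$$
By (11), $\hat h(y)<\rho$. As $D(y)\le e\le r$, this contradicts the assumption on $\Gamma$. ∎

### 4.2. The genus of a curve with a small pencil

**Proposition 4.2.** *There is a constant $c_5$ such that for all $x$, with $\gamma=\gamma(x)$ and with $a$ as in Corollary 3.3,*
$$
\delta(x)\le c_5\bigl(\log2\gamma+\gamma^{a+2}\,\hat h(x)\bigr).
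$$

*Proof.* If $D(x)\le\gamma$, use Proposition 1.3.2. Let $D(x)>\gamma$, and put $\rho=(2\gamma)^{-a}$. By Corollary 3.3, only finitely many points $y$ satisfy $D(y)\le\gamma$ and $\hat h(y)\le\rho$. Their closures in $B\times\mathbb P^1$ are different from the closure of $x$, and so meet it in a finite set.

Let $\varphi\in L=K(x)$ be a function of degree $\gamma$. It is not a $p$th power, by the minimality of $\gamma$. The curve of $L$ maps birationally onto the closure of $x$. Hence, for a general $\beta\in k$, the fibre $\varphi^{-1}(\beta)$ consists of $\gamma$ distinct places $w_i$, and their images form a set $\Gamma$ of $\gamma$ distinct pairs satisfying the assumption of Proposition 4.1. Let $A_i\in V_N(l)$ be the form given by that proposition for the image of $w_i$.

Let $X\in L^2$ represent $x$. We claim that the values $A_i(X)$ are linearly independent over $k(\varphi)$. Otherwise $\sum P_i(\varphi)A_i(X)=0$, where the polynomials $P_i$ do not all vanish at $\beta$. Scale $X$ to have norm $1$ at $w_i$, and reduce at $w_i$. We get $P_i(\beta)=0$ for each $i$, a contradiction.

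Thus the $A_i(X)$ span $L$ over $k(\varphi)$. Lemma 1.3.1 gives $\delta(x)\le2(N\hat h(x)+sl)$, and it remains to insert the bounds for $N$ and $l$. ∎

### 4.3. Main theorems

In the following statements $k$ is algebraically closed of characteristic $p>0$, and $f\in K(z)$ is a map of degree $d\ge2$ satisfying $(*)$. All constants depend on $K$ and $f$. Put
$$
\nu(x)=\min\bigl(D(x),1/\hat h(x)\bigr),
$$
so that $\nu(x)=D(x)$ for preperiodic $x$.

**Theorem 1.** *Let $\kappa$ satisfy (10). There is a constant $C$ such that for every $x\in\mathbb P^1(\overline K)$*
$$
\kappa\log\nu(x)-C\le\frac{2g(x)}{D(x)}\le C\log(2D(x))+2D(x)\hat h(x).
$$
*In particular, the genus of a dynatomic curve of large degree $D$ lies between two positive constant multiples of $D\log D$.*

*Proof.* The upper bound is Proposition 1.3.2. For the lower bound put $T=\nu(x)/(2C_0)$. If $T<T_0$, it holds for a suitable $C$, since $\delta(x)\ge0$. If $T\ge T_0$, then $\deg Z(T)\le C_0T<D(x)$, so $x\notin Z(T)$. As $\hat h(x)\le1/T$, this means that $\delta(x)>\kappa\log T$. ∎

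**Theorem 2.** *There are $C,\theta>0$ such that for every $x\in\mathbb P^1(\overline K)$*
$$
\gamma(x)\ge C^{-1}\nu(x)^\theta .
$$
*Moreover, there is $A>0$ such that, for every $r\ge1$, at most $(2r)^A$ points $x\in\mathbb P^1(\overline K)$ satisfy $\gamma(x)\le r$ and $\hat h(x)\le(2r)^{-A}$.*

*Proof.* If $\gamma(x)^{a+2}\le\nu(x)$, then $\gamma(x)^{a+2}\hat h(x)\le1$. In this case Theorem 1 and Proposition 4.2 give
$$
\kappa\log\nu(x)\le c_5\log\gamma(x)+O(1).
$$
So the first assertion holds with $\theta=\min\bigl(\kappa/c_5,\,1/(a+2)\bigr)$.

We may assume $C\ge1$. Put $r'=(Cr)^{1/\theta}$, and choose $A$, independent of $r$, such that $(2r)^A\ge C_0(2r')^a$. For $x$ as in the second assertion we have $\nu(x)\le r'<1/\hat h(x)$. Hence $D(x)\le r'$, and Corollary 3.3 applies. ∎

The gonality of a function field is at least that of any of its subfields [P, Proposition A.1]. So Theorem 2 shows, in particular, that $f$ has at most $(2r)^A$ preperiodic points in any finite extension of $K$ of gonality $r$.

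**Theorem 3.** *There is $\alpha>1$ such that all but $o(d^n)$ of the $d^n+1$ solutions of $f^n(x)=x$, counted with multiplicities, satisfy $\gamma(x)\ge\alpha^n$.*

*Proof.* Choose $v$ with $\chi_v>0$. Favre and Rivera-Letelier proved that a map of degree $d$ with positive Lyapunov exponent, over a complete algebraically closed non-archimedean field, has $(1+o(1))d^n$ repelling classical points fixed by its $n$th iterate [FR, Théorème B (3)]. These are simple solutions of $f^n(x)=x$. By Theorem 2, at most $(2\alpha^n)^A$ of them have $\gamma(x)\le\alpha^n$. Take $\alpha>1$ with $\alpha^A<d$. ∎

Since $\gamma(x)\le g(x)+1$ and $\gamma(x)\le(g_B+1)D(x)$, the genus and the degree of these curves are also exponential in $n$.

**Theorem 4.** *Let $M/K$ be a separable algebraic extension whose finite subextensions have bounded root discriminants. Then there is $\rho>0$ such that only finitely many $x\in\mathbb P^1(M)$ satisfy $\hat h(x)\le\rho$.*

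*In particular, suppose that a Galois extension of $K$ contains infinitely many preperiodic points of $f$. Then either it ramifies at infinitely many places, or at some place its upper ramification groups $G^u$ are non-trivial for all $u$.*

*Proof.* The function $\delta$ is bounded on $\mathbb P^1(M)$. Choose $T\ge T_0$ such that $\kappa\log T$ exceeds this bound, and put $\rho=1/T$. The points in question lie in the finite set $Z(T)$.

For the second assertion, suppose that $G^u=1$ at $v$, where $u\ge0$. Then $v$ contributes at most $u+1$ to the root discriminant of any finite subextension [Se, Ch. IV]. So if both alternatives failed, the root discriminants would be bounded, contrary to the first assertion. ∎
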